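# Symplectic sums, rational blowdowns and Kodaira dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Usher determined, up to diffeomorphism, the positive-genus symplectic sums of Kodaira dimension at most zero. He left open the symplectic deformation types of these sums, and asked whether rational blowdown can produce new manifolds of Kodaira dimension zero. We answer both questions. We also prove that rational blowdown never decreases Kodaira dimension, which answers a question of H. Park and D. Shin. The main tool is a minimal model program, with flips, for symplectic rational blowdowns.

## 1. Introduction

Symplectic 4-manifolds are closed and connected. We write $X\simeq X'$ for deformation equivalence, meaning a diffeomorphism followed by a path of symplectic forms. We call $X$ and $X'$ *birational* if they are related by blowups, blowdowns and deformation equivalences. The Kodaira dimension is $\kappa(X)$. When $\kappa(X)\ge0$, the minimal model is $X_{\min}$.

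A *Wahl chain* is a linear chain of symplectic spheres, meeting positively and transversely, with squares $-b_1,\dots,-b_\ell$. Here $[b_1,\dots,b_\ell]=p^2/(pq-1)$ for coprime $0<q<p$. A *rational blowdown* of $X$ replaces neighbourhoods of finitely many disjoint Wahl chains by the rational homology balls $B_{p,q}$. The operation is due to Fintushel–Stern and J. Park, and Symington [Sy] showed that it is symplectic.

### Previous results

* Usher [U] proved that a smoothly nontrivial, relatively minimal sum along surfaces of positive genus has $\kappa\ge0$. If $\kappa=0$, then both summands are rational or ruled. The sum is then diffeomorphic to the K3 surface, the Enriques surface, or one of an explicit list of torus bundles, according as two, one or none of the summands are rational. He noted that on the torus bundles the form is deformation equivalent to a Thurston form. He left the deformation type open in the other two cases, and posed the question about rational blowdowns.
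* Dorfmeister [D] treated sums along spheres, including the rational blowdown of a $(-4)$-sphere (the case $p=2$). He showed that these do not decrease $\kappa$ and give no new diffeomorphism types with $\kappa=0$. Monotonicity of $\kappa$ for positive-genus sums is due to Li and Yau; see [D].
* For general $(p,q)$, the result of Park and Shin [PS] is that $X$ is rational if its rational blowdown is. They asked whether $\kappa$ is always non-decreasing.

### New results

**Theorem A.** *Let $Z$ be a rational blowdown of $X$ along any finite collection of disjoint Wahl chains.*

1. *$\kappa(Z)\ge\kappa(X)$. If $\kappa(X)\ge0$, then also $K_{Z_{\min}}^2\ge K_{X_{\min}}^2$.*
2. *If $\kappa(Z)=0$, then exactly one of the following holds:*
   * *$\kappa(X)=0$ and $Z_{\min}\simeq X_{\min}$;*
   * *$X$ is rational and $Z_{\min}$ is symplectomorphic to a Kähler Enriques surface.*

**Theorem B.** *Let $Z$ be a smoothly nontrivial, relatively minimal symplectic sum along surfaces of positive genus, with any gluing map, and suppose $\kappa(Z)=0$. If both summands are rational, then $Z$ is deformation equivalent to a Kähler K3 surface. If exactly one is rational, then $Z$ is symplectomorphic to a Kähler Enriques surface.*

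Together these give the following extension of Usher's theorem. As in [U], a sum is *of blowup type* if one summand is an $S^2$-bundle with a section, possibly blown up away from the section.

**Theorem C.** *Let $Z$ be built from $X_1,\dots,X_n$ by any finite sequence of the following operations: symplectic sums of two manifolds along connected surfaces of any genus, rational blowdowns, blowups, blowdowns and deformations.*

1. *If $\kappa(Z)=-\infty$, then every $X_i$ is rational or ruled, and every positive-genus sum used is of blowup type.*
2. *If $\kappa(Z)=0$ and $Z$ is birational to no $X_i$, then $Z_{\min}$ is deformation equivalent to a Kähler K3 surface, or symplectomorphic to a Kähler Enriques surface, or diffeomorphic to a torus bundle in Usher's list.*

The proof of Theorem A is modelled on the minimal model program for degenerations of algebraic surfaces [KM1, HTU]. Flips were applied to fillings and rational ball embeddings in [PPSU, EU], and degenerating spheres to orbifold curves is an idea used in [ES]. In our setting there is no global complex structure. However, each flip needs one only near a single sphere, where it can be arranged.

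### Results used

We identify homology with cohomology. Coefficients are real unless stated otherwise. A *curve* is a compact irreducible $J$-holomorphic curve. We freely use positivity of intersections and the adjunction inequality.

**(S1)** (See [L, MS, M1].) The number $\kappa$ is a birational invariant. It equals $-\infty$ exactly for rational and ruled manifolds, and $K\cdot[\omega]<0$ implies $\kappa=-\infty$. Suppose $\kappa\ge0$. Then the birational class determines the minimal model up to $\simeq$. We have $K=M+\sum E_i$, where $M$ is the pullback of $K_{X_{\min}}$ and the $E_i$ are exceptional classes. Moreover $M^2\ge0$ and $M\cdot[\omega]\ge0$. We have $\kappa=0$ if and only if $M=0$, and $\kappa=2$ if and only if $M^2>0$. A minimal manifold with $\kappa=0$ has $2K=0$ in integral cohomology.

**(S2)** ([M1, T1] and Gromov compactness.) For every tame $J$, every exceptional class is represented by a union of $J$-spheres. The same holds for the line or fibre class of a rational or ruled manifold. If $b^+>1$, then $K$ is a non-negative combination of curves for every tame $J$.

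**(S3)** ([T2, Prop. 3.3]; see also [F].) In an almost complex 4-manifold, consider effective $J$-holomorphic cycles that are properly contained in an exhausting sequence of open sets and have locally uniformly bounded area. A subsequence converges, as currents, to a locally finite effective $J$-holomorphic cycle.

**(C1)** ([KM2, §§2.3, 4.1].) A normal surface singularity whose discrepancies, defined by numerical pullback, all exceed $-1$ is a quotient singularity. Only finitely many divisors over a quotient singularity have negative discrepancy.

**(C2)** ([KM1, §11.4], [W].) Let $U\to V$ be a proper bimeromorphic map onto a germ of a quotient singularity or of a smooth point, where $U$ has only Wahl singularities. Then $U$ has a $\mathbb Q$-Gorenstein smoothing over a disc, and this smoothing blows down to a deformation of $V$.

**(C3)** ([KSB, §3], [BC].) After a finite base change, every smoothing of a quotient singularity $V$ is the blowdown of a $\mathbb Q$-Gorenstein smoothing of an *M-resolution* $U^+\to V$. The blowdown is an isomorphism on the nonzero fibres. Here $U^+\to V$ is proper and bimeromorphic, $U^+$ has only Wahl singularities, and $K_{U^+}$ is relatively nef. If $V$ is smooth, we take $U^+=V$.

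Further cited results are stated where they are needed.

## 2. Tame surfaces

The *Wahl singularity* is $\mathbb C^2/G$, where $G=\frac1{p^2}(1,pq-1)$. The exceptional set of its minimal resolution is a Wahl chain. Its $\mathbb Q$-Gorenstein smoothings are pulled back from the family
$$\{xy=z^p+s\}/\mu_p,\qquad \mu_p\text{ acting with weights }(1,-1,q),\tag{1}$$
whose Stein Milnor fibre is $B_{p,q}$ [KSB, E].

**Definition.** A *tame surface* is a compact connected space $Y$ with a finite subset $\Sigma$ such that:

* $Y\setminus\Sigma$ is a 4-manifold with an almost complex structure $J$;
* near each point of $\Sigma$, $(Y,J)$ is a complex surface with a Wahl singularity;
* on the minimal resolution $X=X(Y)$, the structure $J$ is tamed by a symplectic form.

We allow $\Sigma=\emptyset$. We write $D=\bigcup D_j\subset X$ for the exceptional set. The forms taming $J$ make up a convex set, so $X(Y)$ has a well-defined deformation class.

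**Lemma 2.1.**

1. *Complex blowups and blowdowns inside the region where $J$ is integrable preserve the existence of a taming form. Up to deformation, they are symplectic blowups and blowdowns.*
2. *A tame surface has an orbifold symplectic form $\omega_Y$ which tames $J$ and is the standard form in holomorphic orbifold coordinates $w\in\mathbb C^2$ near each point of $\Sigma$.*

*Proof.* It is standard that a complex blowup is tamed by a small symplectic blowup form. It remains to push a taming form $\omega$ down under the contraction of a $(-1)$-curve or of a Wahl chain.

Let $B/G$ be a chart at the image point, with $G$ trivial in the first case. The map from $B\setminus0$ to the resolution is meromorphic, so it becomes holomorphic on an iterated blowup of $B$. Pull $\omega$ back to this blowup and push it forward to $B$. We get a closed $G$-invariant current $\Theta$ with positive $(1,1)$-part. Away from $0$ it is smooth and taming.

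Write $\Theta=d\alpha$, with $\alpha$ invariant and smooth away from $0$. Let $\rho_\epsilon$ be a radial mollifier, and let $\chi$ be a radial cutoff equal to $1$ near $0$. Put
$$\omega'=d\big(\alpha+\chi(\alpha*\rho_\epsilon-\alpha)\big).$$
Where $\chi=1$, this is $\Theta*\rho_\epsilon$, which is smooth with strictly positive $(1,1)$-part. Elsewhere it converges smoothly to $\Theta$ as $\epsilon\to0$. So $\omega'$ is taming for small $\epsilon$, and it agrees with $\omega$ near $\partial B$. This proves (1).

For (2), note that $\det$ is nontrivial on $G$. Hence the invariant constant form $\omega'(0)$ has type $(1,1)$, and it is standard after a linear change of coordinates. Write $\omega'-\omega'(0)=d\beta$, with $\beta$ invariant and $\beta=O(|w|^2)$. Subtracting $d(\chi(w/\delta)\beta)$ changes $\omega'$ by $O(\delta)$ and makes it constant near $0$. ∎

### The rational blowdown $Z(Y)$

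Remove small cones $\{|w|<\epsilon\}/G$ from $(Y,\omega_Y)$, and glue in suitably rescaled copies of the $B_{p,q}$ along the contact boundaries. Call the result $Z(Y)$. The gluing contactomorphism is unique up to isotopy [Min].

By the equivariant Darboux theorem, this construction works for any orbifold form taming $J$, and it works in families. Such forms make up a convex set, so $Z(Y)$ is well defined up to $\simeq$.

Every rational blowdown arises in this way. A union of Wahl chains $D\subset(X,\omega)$, once its intersections are made orthogonal, has a toric neighbourhood [Sy]. Choose a tame $J$ that is toric Kähler there, and contract $D$ to get $Y$. The form $\omega_Y$ can be taken torus-invariant near $\Sigma$.

Truncating the moment wedges of $\omega_Y$ near their vertices gives a second form on $X$ which tames $J$ and is torus-invariant near $D$. Symington's surgery on this form restores the wedges and performs nodal trades, which gives $Z(Y)$ [Sy, E]. The segment joining this form to $\omega$ induces a deformation between the two rational blowdowns.

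### Comparison with holomorphic smoothings

Let $U$ be either all of $Y$ or a compact domain with smooth boundary, possibly disconnected, with $\Sigma\subset\operatorname{int}U$. Suppose that $J$ is integrable near $U$, and let $\{U_t\}$ be a $\mathbb Q$-Gorenstein smoothing of $U$, defined on a neighbourhood of $U$.

Trivialize the family smoothly near $\partial U$, and put $Z_t=(Y\setminus U)\cup U_t$. Give $Z_t$ an almost complex structure $J_t$ as follows. It equals $J$ on $Y\setminus U$, and it equals the complex structure of $U_t$ outside a collar of $\partial U_t$. On the collar it interpolates between them, in such a way that $J_t\to J$ as $t\to0$.

**Lemma 2.2.** *For small $t\neq0$, the structure $J_t$ is tamed by a symplectic form $\omega_t$ with $(Z_t,\omega_t)\simeq Z(Y)$.*

*Proof.* Work near one singular point. Choose $r$ so small that, on $\{|w|\le4r\}$, we have $\omega_Y=dd^c|w|^2$ and the family is pulled back from (1). Extend the smooth trivialization over the complement of the cones $\{|w|<r\}$. Use it to transport $|w|^2$ and $\omega_Y$ to $Z_t$. For small $t$, the function $|w|^2$ remains strictly plurisubharmonic on the shell $\{r\le|w|\le4r\}$, and the transported form tames $J_t$.

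Embed the total space of (1) in some $\mathbb C^n$ by invariant monomials, and let $\psi$ be the squared norm. It is strictly plurisubharmonic on the smooth fibres. On the central fibre it increases along rays. Choose $\delta>0$ with $\delta\psi<r^2$ on $\{|w|\le4r\}$.

On the shell, let $\varphi_t$ be a regularized maximum of $|w|^2$ and $2r^2+\delta\psi$. It equals the first function for $|w|\ge2r$, and the second near $|w|=r$. Extend it by the second function over the rest of the Milnor fibre. Then $\varphi_t$ is strictly plurisubharmonic.

On $\{3r\le|w|\le4r\}$, the 1-form $d^c\varphi_t$ converges to the standard primitive of $\omega_Y$. Patch these two primitives with a cutoff. For small $t$ this gives a closed form $\omega_t$ that tames $J_t$, equals $dd^c\varphi_t$ inside, and equals $\omega_Y$ outside.

Convex combinations of $\varphi_t$ and $\psi$ have no critical points in the shell, because they increase radially there. So $\{\varphi_t\le9r^2\}$ is Stein homotopic to $B_{p,q}$. Its contact boundary converges to the standard $S^3/G$. Thus $(Z_t,\omega_t)\simeq Z(Y)$. ∎

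**Lemma 2.3.** *Let $S\subset X$ be a finite union of curves and points near which $J$ is integrable. Let $\Gamma$ be an embedded $J$-sphere. Then there are structures $J'$, arbitrarily $C^0$-close to $J$, which are integrable near $S\cup\Gamma$ and agree with $J$ along $\Gamma$ and on a fixed neighbourhood of $S$.*

*Proof.* If $\Gamma\subset S$, there is nothing to prove. Otherwise $\Gamma\cap S$ is finite. Near each of its points, choose holomorphic coordinates in which $\Gamma$ is an axis. These give, locally, a holomorphic structure on the normal bundle $\nu$ of $\Gamma$ and a holomorphic tubular neighbourhood map.

Extend the holomorphic structure over $\Gamma$ by a partition of unity. This is possible because every $\bar\partial$-operator over a Riemann surface is integrable. Extend the tubular neighbourhood map so that its derivative is complex linear along the zero section.

The complex structure of $\nu$ then pushes forward to an integrable $J_1$ near $\Gamma$. It agrees with $J$ along $\Gamma$ and near $\Gamma\cap S$. Interpolate between $J_1$ and $J$ on a sufficiently thin neighbourhood of $\Gamma$, making no change where they agree. ∎

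If $S=D$ and $J'$ is close enough to $J$, the same forms on $X$ and $Y$ tame $J'$. So this change affects neither $X(Y)$ nor $Z(Y)$.

## 3. Negative curves

Fix a tame surface $Y$, and write $X=X(Y)$ and $Z=Z(Y)$. The links of the singular points are rational homology spheres, and the $B_{p,q}$ are rational homology balls. Hence there are isometries
$$H^2(Z)\cong H^2_c(Y\setminus\Sigma)\cong D^\perp\subset H^2(X).$$
In particular $b^+(Z)=b^+(X)$. Under these identifications $[\omega_Z]=[\omega_Y]$, and $K_Z$ is the orthogonal projection of $K_X$:
$$K_Z=K_X+\Delta,\qquad \Delta=\sum d_jD_j,\quad 0<d_j<1.\tag{2}$$
The numbers $-d_j$ are the discrepancies of the $D_j$.

Let $\Gamma\not\subset D$ be a curve in $X$. Since $D$ is negative definite and $\Gamma\cdot D_j\ge0$, the projection of $\Gamma$ to $D^\perp$ has the form
$$\widehat\Gamma=\Gamma+\sum a_jD_j,\qquad a_j\ge0.$$
By Stokes' theorem, $[\omega_Z]\cdot\widehat\Gamma=\int_\Gamma\omega_Y>0$.

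**Lemma 3.1.** *Let $A$ be an exceptional class of $Z$, or the line or fibre class if $Z$ is rational or ruled. Then $A=\sum m_i\widehat\Gamma_i$ for some curves $\Gamma_i\not\subset D$ and some $m_i>0$.*

*Proof.* Construct $Z$ using cones of radius $\epsilon$. Choose a tame $J_\epsilon$ that equals $J$ outside the cones of radius $2\epsilon$. By (S2), $A$ is represented by a $J_\epsilon$-holomorphic cycle $C_\epsilon$. Its symplectic area $[\omega_Y]\cdot A$ does not depend on $\epsilon$. So the areas of the $C_\epsilon$ are uniformly bounded on each compact subset of $Y\setminus\Sigma$.

By (S3), a subsequence with $\epsilon\to0$ converges to an effective $J$-holomorphic cycle in $Y\setminus\Sigma$. Near $\Sigma$ the structure is integrable, so the Remmert–Stein theorem extends this cycle analytically across $\Sigma$. It therefore has finitely many components. Their proper transforms are curves $\Gamma_i\subset X$; let $m_i$ be their multiplicities.

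For every closed 2-form $\rho$ with compact support in $Y\setminus\Sigma$,
$$[\rho]\cdot A=\lim\int_{C_\epsilon}\rho=\sum m_i\int_{\Gamma_i}\rho=[\rho]\cdot\sum m_i\widehat\Gamma_i .$$
Such forms represent all of $H^2(Z)$. ∎

**Lemma 3.2.** *Let $\Gamma\not\subset D$ be a curve with $(K_X+\Delta)\cdot\Gamma<0$.*

1. *If $\widehat\Gamma^2<0$, then $\Gamma$ is an embedded sphere of square $-1$.*
2. *If $\widehat\Gamma^2\ge0$, then $\kappa(X)=\kappa(Z)=-\infty$.*

*Proof.* (1) We have $\Gamma^2\le\widehat\Gamma\cdot\Gamma=\widehat\Gamma^2<0$ and $K_X\cdot\Gamma\le(K_X+\Delta)\cdot\Gamma<0$. Adjunction gives $\Gamma^2+K_X\cdot\Gamma\ge-2$, with equality only for an embedded sphere. The claim follows.

(2) The class $\widehat\Gamma$ meets every curve non-negatively. Indeed, it is orthogonal to $D$, it satisfies $\widehat\Gamma\cdot\Gamma\ge0$, and positivity of intersections handles all other curves. Also
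$$K_X\cdot\widehat\Gamma=K_Z\cdot\widehat\Gamma=(K_X+\Delta)\cdot\Gamma<0.$$
So $K_X$ is not a non-negative combination of curves. By (S2), $b^+(X)=b^+(Z)=1$.

Let $W$ be $X$ or $Z$, and suppose $\kappa(W)\ge0$. Write $K_W=M+\sum E_i$ as in (S1). Both $M$ and $\widehat\Gamma$ have non-negative square and pair non-negatively with the symplectic class. Since $b^+=1$, the light cone lemma gives $M\cdot\widehat\Gamma\ge0$. Also $E_i\cdot\widehat\Gamma\ge0$, by (S2) if $W=X$ and by Lemma 3.1 if $W=Z$. Hence $K_W\cdot\widehat\Gamma\ge0$, a contradiction. ∎

## 4. The minimal model program

For a divisor $F$ over a singular point of $Y$, let $a(F,Y)$ be its discrepancy. Let $\mathcal N(Y)$ be the set of those $F$ with $a(F,Y)<0$. This set is finite by (C1), and it contains every $D_j$ by (2). Put
$$\sigma(Y)=-\sum_{F\in\mathcal N(Y)}a(F,Y).$$
This number depends only on the list of singularities of $Y$.

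**Proposition 4.1.** *Let $\Gamma$ be as in Lemma 3.2(1). There is a tame surface $Y^+$ such that:*

1. *$X(Y^+)$ is birational to $X(Y)$, and $Z(Y^+)$ is birational to $Z(Y)$.*
2. *If $\Gamma\cap D=\emptyset$, then $Y^+$ has the same singularities as $Y$, and $b_2(X(Y^+))<b_2(X(Y))$.*
3. *If $\Gamma\cap D\ne\emptyset$, then $|\mathcal N(Y^+)|\le|\mathcal N(Y)|$ and $\sigma(Y^+)<\sigma(Y)$.*

*Proof.* **Contraction.** By Lemma 2.3, we may assume that $J$ is integrable near $D\cup\Gamma$. This configuration is negative definite, because $\widehat\Gamma^2<0$. Let $\bar\Gamma$ be the image of $\Gamma$ in $Y$. By Grauert's criterion, a neighbourhood $U$ of $\bar\Gamma$ admits a contraction $f:U\to V$ of $\bar\Gamma$ to a normal point $Q$.

Since $K_U\cdot\bar\Gamma<0$ and $\bar\Gamma^2<0$, we have $K_U\equiv f^*K_V+c\,\bar\Gamma$ with $c>0$. So every divisor $F$ over $Q$ satisfies
$$a(F,V)=a(F,U)+c\cdot\operatorname{ord}_F(\bar\Gamma)\ \ge\ a(F,U)>-1.\tag{3}$$
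By (C1), $Q$ is a quotient singularity or a smooth point.

**Flip.** By (C2), after shrinking $V$, there is a $\mathbb Q$-Gorenstein smoothing $\{U_t\}$ with contractions $f_t:U_t\to V_t$ onto the fibres of a deformation of $V$. The divisor $-K_U$ is $f$-ample. Relative ampleness is an open condition, so $-K_{U_t}$ is $f_t$-ample for small $t$.

For $t\ne0$ the surface $U_t$ is smooth. Each curve contracted by $f_t$ has negative square and negative canonical degree, so it is a $(-1)$-curve. Two such curves cannot meet, by negative definiteness. Since $V_t$ is normal, it follows that $V_t$ is smooth and that $f_t$ is a blowup at finitely many points, possibly none.

Apply (C3) to the smoothing $\{V_t\}$, and make the same base change in all the families. We get an M-resolution $f^+:U^+\to V$ and a $\mathbb Q$-Gorenstein smoothing of $U^+$ with $U_t^+\cong V_t$ for $t\neq0$. Define
$$Y^+=(Y\setminus U)\cup U^+.$$

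The minimal resolutions of $U$ and $U^+$ are both resolutions of $V$, so they differ by complex blowups and blowdowns. By Lemma 2.1, $Y^+$ is a tame surface and $X(Y^+)$ is birational to $X(Y)$.

**The rational blowdowns.** At the singular points outside $U$, choose the same local $\mathbb Q$-Gorenstein smoothings for $Y$ and for $Y^+$. Near the boundary, the families $\{U_t\}$, $\{V_t\}$ and $\{U_t^+\}$ coincide. Use the same trivialization and the same interpolation there to construct $(Z_t,J_t)$ from $Y$ and $(Z_t^+,J_t^+)$ from $Y^+$.

Then $(Z_t,J_t)$ is the complex blowup of $(Z_t^+,J_t^+)$ at finitely many points of the integrable region. By Lemma 2.2, these two almost complex manifolds are tamed by forms in the deformation classes of $Z(Y)$ and $Z(Y^+)$ respectively. Lemma 2.1(1) and the convexity of taming forms now show that $Z(Y)$ is deformation equivalent to a blowup of $Z(Y^+)$. This proves (1).

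**Discrepancies.** If $\Gamma\cap D=\emptyset$, then $V$ is smooth and $Y^+$ is the ordinary blowdown of $\Gamma$. This proves (2).

In general, $K_{U^+}$ is $f^+$-nef. The negativity lemma gives $K_{U^+}\equiv f^{+*}K_V-B$ with $B$ effective. Together with (3), this yields
$$a(F,U^+)\ge a(F,V)\ge a(F,U)$$
for all $F$ over $Q$. Hence $\mathcal N(Y^+)\subset\mathcal N(Y)$, and no term of $\sigma$ increases. If $\Gamma$ meets $D_j$, then $\operatorname{ord}_{D_j}(\bar\Gamma)>0$. So the second inequality is strict for $F=D_j\in\mathcal N(Y)$. This proves (3). ∎

**Theorem 4.2.** *Let $Z$ be a rational blowdown of $X$. Either $\kappa(X)=\kappa(Z)=-\infty$, or there is a tame surface $Y'$ such that:*

* *$X(Y')$ is birational to $X$, and $Z(Y')$ is birational to $Z$;*
* *$K_{X(Y')}+\Delta'$ is non-negative on every curve;*
* *$Z(Y')$ is minimal, with $\kappa\ge0$.*

*Proof.* Assume that $\kappa(X)$ and $\kappa(Z)$ are not both $-\infty$. Write $X=X(Y)$ and $Z=Z(Y)$. As long as some curve has $(K+\Delta)\cdot\Gamma<0$, it is not contained in $D$ and it falls under case (1) of Lemma 3.2. So we can apply Proposition 4.1.

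Throughout this process, the total length of the Wahl chains is at most the initial value of $|\mathcal N(Y)|$. There are finitely many Wahl chains of each length $\ell$, because $\sum b_i=3\ell+1$. Hence $\sigma$ takes only finitely many values, and only finitely many steps have $\Gamma\cap D\neq\emptyset$. After the last such step, $b_2$ decreases at every step. So the process stops, at some $Y'$ with the first two properties.

If $Z(Y')$ were non-minimal, rational or ruled, it would have a class $A$ as in Lemma 3.1 with $K\cdot A<0$. That lemma would then give a curve on which $K+\Delta'$ is negative. This proves the third property. ∎

## 5. Proof of Theorem A

We first identify the exceptional case.

**Lemma 5.1.** *A symplectic manifold that is deformation equivalent to a Kähler Enriques surface is symplectomorphic to one.*

*Proof.* Enriques surfaces form a connected family. So we may assume that the given form $\omega$ is joined by a path to a Kähler form on an Enriques surface without $(-2)$-curves. The Kähler cone of such a surface is a whole component of $\{a\in H^2:a^2>0\}$, so it contains $[\omega]$.

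Thus $\omega$ is both cohomologous and deformation equivalent to a Kähler form. When $b^+=1$, cohomologous forms joined by a path of symplectic forms are isotopic [M2, LL]. ∎

**Proposition 5.2.** *Suppose that $b_1(X)=0$, and that $C\subset X$ is a symplectic $(-4)$-sphere with $[C]=-2K_X$. Then the rational blowdown of $C$ is deformation equivalent to a Kähler Enriques surface.*

*Proof.* We have $K_X\cdot[\omega]<0$ and $K_X^2=-1$. So $X$ is a ten-fold blowup of $\mathbb{CP}^2$. Let $E_1,\dots,E_{10}$ be the exceptional classes of this blowup. Then $[C]=6H-2\sum E_i$.

*The pair $(X,C)$ is unique up to deformation.* Choose a tame $J$ that makes $C$ holomorphic and is generic away from $C$. Every simple $J$-sphere other than $C$ then has $c_1\ge1$, and hence has square at least $-1$.

Represent $E_i$ by a union of $J$-spheres. Since $E_i^2<0$, some component $A$ has $A\cdot E_i<0$, and therefore $A^2<0$. We have $A\ne C$, because $C\cdot E_i=2$. So $A$ is an embedded $(-1)$-sphere. Distinct exceptional classes intersect non-negatively, so $[A]=E_i$.

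We thus get ten disjoint exceptional spheres. After a small perturbation, each meets $C$ positively and transversely in two points. Make these intersections orthogonal [G, Lemma 2.3] and blow the spheres down. Then $C$ becomes a symplectic sphere of degree six in $\mathbb{CP}^2$ with ten positive nodes.

Barraud [Ba] proved that a symplectic sphere in $\mathbb{CP}^2$ with only positive nodes is isotopic, through such spheres, to a complex curve. Shrink the ten blowups and carry them along this isotopy; see [LM, §2] for blowing up crossings in families. This deforms $(X,C)$ to the complex blowup of a rational sextic at its ten nodes, together with the proper transform. Rational nodal sextics form a connected family, which gives the uniqueness.

*The complex model.* We may now assume that $X$ is projective and $C\in|-2K_X|$. Let $Y$ be the contraction of $C$.

The double cover of $X$ branched along $C$ has trivial canonical bundle. Its irregularity is $h^1(\mathcal O_X)+h^1(K_X)=0$, so it is a K3 surface. Hence $Y$ has a double cover $\widetilde Y$, étale away from the singular point, which is a K3 surface with one node.

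By Serre duality, $H^2(Y,T_Y)$ is dual to $\operatorname{Hom}(T_Y,\mathcal O(K_Y))$. An element of this space pulls back to a holomorphic 1-form on the smooth locus of $\widetilde Y$. Such a form extends to the K3 resolution, so it vanishes. Thus $H^2(Y,T_Y)=0$. It follows that the local $\mathbb Q$-Gorenstein smoothing extends to a smoothing $\{Y_t\}$ of $Y$ [LP, §2].

By Lemma 2.2 with $U=Y$, the complex surface $Y_t$ is tamed by a form in the deformation class of $Z(Y)$. It has $b_1=0$, $b_2=10$ and, by (2), numerically trivial canonical class. So it is an Enriques surface. A straight segment joins the taming form to a Kähler form. ∎

### Proof of Theorem A(2)

Suppose $\kappa(Z)=0$. By Theorem 4.2, we may replace $X$ and $Z$ by the birational manifolds $X(Y')$ and $Z(Y')$. Then $Z$ is minimal, so (2) gives $K_X=-\Delta$.

If $D=\emptyset$, then $X=Z$, which is the first alternative.

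Suppose $D\ne\emptyset$. Then $K_X\cdot[\omega]<0$, so $X$ is rational or ruled. In an irrational ruled manifold, every sphere has zero intersection with the fibre class, whereas $K_X$ has intersection $-2$ with it. Since $K_X=-\Delta$, the manifold $X$ is rational. In particular $b_1(Z)=0$.

The simply connected cover $\{xy=z^p+s\}$ of $B_{p,q}$ carries the nowhere vanishing form $dx\wedge dz/x$, on which $\mu_p$ acts with weight $q$. So the canonical class of $B_{p,q}$ has order exactly $p$ in $H^2(B_{p,q};\mathbb Z)\cong\mathbb Z/p$. But $2K_Z=0$ integrally, by (S1). Hence every chain has $p=2$, and is a single $(-4)$-sphere.

Rationally blow down all of these spheres except one, say $C$, and call the result $X''$. Then $b_1(X'')=0$, and $Z$ is the rational blowdown of $C\subset X''$. Equation (2) gives $K_{X''}+\frac12[C]=0$. By Proposition 5.2, $Z$ is deformation equivalent to a Kähler Enriques surface. So is the minimal model of the original manifold, and Lemma 5.1 completes the proof. ∎

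### Proof of Theorem A(1)

We may assume $\kappa(X)\ge0$. Again replace $X$ and $Z$ by $X(Y')$ and $Z(Y')$. Then $Z$ is minimal, $\kappa(Z)\ge0$, and $K_Z=K_X+\Delta$ is non-negative on curves. Write $K_X=M+\sum E_i$.

*Claim: $M\cdot D_j\ge0$ for all $j$.*

Regard $X$ itself as a tame surface without singular points. Since $\kappa(X)\ge0$, Lemma 3.2 shows that any curve with $K_X\cdot\Gamma<0$ is an embedded $(-1)$-sphere. By Lemma 2.3, make $J$ integrable near $\Gamma$ without changing it near $D$. Then blow $\Gamma$ down. Repeat this, with the image of $D$ in place of $D$.

Since $b_2$ drops at each step, we reach a manifold whose canonical class is non-negative on curves. It is minimal by (S2). The composite map $g:X\to X_{\min}$ is holomorphic near $D$, so $g_*[D_j]$ is zero or the class of a curve. Therefore $M\cdot D_j=K_{X_{\min}}\cdot g_*[D_j]\ge0$, as claimed.

Now return to the structure $J$ of $Y'$. Put $P=\sum E_i+\Delta$, so that $K_Z=M+P$. By (S2), $P$ is a non-negative combination of curves, so $K_Z\cdot P\ge0$. By the claim, $M\cdot P=M\cdot\Delta\ge0$. Hence
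$$K_Z^2=M^2+M\cdot P+K_Z\cdot P\ \ge\ M^2=K_{X_{\min}}^2 .$$

In particular, $\kappa(X)=2$ implies $\kappa(Z)=2$. If $\kappa(X)=1$, then part (2) rules out $\kappa(Z)=0$. Since $\kappa(Z)\ge0$, we have $\kappa(Z)\ge\kappa(X)$ in all cases. ∎

Both alternatives in Theorem A(2) occur. Proposition 5.2 gives the second. For the first, blow up two points on a $(-2)$-curve in a K3 surface and rationally blow down the resulting $(-4)$-sphere [D].

## 6. Proof of Theorem B

By [U, Theorem 3.1], the surfaces $F_i\subset X_i$ are tori in the classes $-K_{X_i}$. In [U, §§3.1–3.2], Usher moves blowups from one summand to the other, which preserves the deformation class of the sum [MSy]. This reduces the problem to
$$X_1=\mathbb{CP}^2\#9\overline{\mathbb{CP}}{}^2,\qquad X_2=\mathbb{CP}^2\#9\overline{\mathbb{CP}}{}^2\ \text{ or }\ S^2\times T^2 .$$
We show that each of these two cases gives a single deformation class, and then exhibit a Kähler member.

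**Step 1: the pairs.** Li and Mak [LM, Theorem 1.4] proved that two symplectic pairs with anticanonical divisor are deformation equivalent whenever some diffeomorphism matches the homology classes of the divisors. On the manifolds above, the symplectic canonical class is unique up to orientation-preserving diffeomorphism [LL]. So each pair $(X_i,F_i)$ is unique up to deformation.

The sum can be performed in families, after rescaling to keep the two areas equal [G]. Its deformation class therefore depends at most on the isotopy class of the gluing map.

**Step 2: the gluing map.** Let $\nu$ be the normal bundle of $F_1$, which is topologically trivial. Let $\mathcal G$ be the group of isotopy classes of automorphisms of $\nu$ that cover orientation-preserving diffeomorphisms of $F_1$. Any two gluing maps differ by an element of $\mathcal G$. The kernel of $\mathcal G\to SL(2,\mathbb Z)$ is generated by gauge transformations, which are classified by $H^1(F_1;\mathbb Z)$.

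A family of symplectic pairs over a circle, with one fibre $(X_1,F_1)$, has a monodromy $g\in\mathcal G$. Summing along the family shows that the gluing maps $\Phi$ and $\Phi\circ g$ give deformation equivalent manifolds. It suffices to show that such monodromies generate $\mathcal G$.

By Step 1, we may take $X_1$ to be a small Kähler blowup of $\mathbb{CP}^2$ at distinct points $p_1,\dots,p_9$ of a smooth cubic $C$, with $F_1$ the proper transform. Every loop of such data gives a family of pairs.

Loops of smooth cubics realize all of $SL(2,\mathbb Z)$. They lift to loops of the data, because configuration spaces of points on a torus are connected.

Next fix $C$ and $p_1,\dots,p_8$, and move $p_9$ around a loop $\gamma\subset C$ that avoids the other points. The normal bundles $\mathcal O_C(3)\otimes\mathcal O_C(-\sum p_i)$ form a line bundle over $C\times S^1$. Its first Chern class is dual to
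$$[\mathrm{pt}\times S^1]-[\operatorname{graph}\gamma]=-[\gamma\times\mathrm{pt}].$$
So the monodromy is the gauge transformation with class $\pm PD[\gamma]\in H^1(C;\mathbb Z)$. Every class arises in this way. Hence the monodromies generate $\mathcal G$.

**Step 3: a Kähler model.** Let $R_1\to\mathbb{CP}^1$ be the rational elliptic surface $y^2=x^3+h(u)$, where $h$ has degree six and simple roots. It has six cuspidal fibres. All its smooth fibres are isomorphic to one elliptic curve $T$, and it is a holomorphic product near each of them.

In the first case let $R_2=R_1$. In the second case let
$$R_2=(\mathbb{CP}^1\times T)\big/\big((\zeta,x)\sim(-\zeta,x+\tau)\big),$$
where $\tau\in T$ has order two. This is an $S^2$-bundle over a torus with a section of square zero, so it is diffeomorphic to $S^2\times T^2$. The function $\zeta^2$ defines an elliptic fibration on it with two double fibres. Every other fibre is homologous to $-K_{R_2}$ and has a holomorphic product neighbourhood with fibre $T$.

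Fix a flat area form $\omega_T$ on $T$. On each $R_i$, with fibration $\pi$, choose a Kähler form $\omega$ whose fibre area is $\int_T\omega_T$. On a product neighbourhood of a smooth fibre, write $\omega=\omega_T+d\alpha$. Replace $\omega$ by
$$\omega-d(\chi\alpha)+\lambda\,\pi^*\omega_{FS},$$
where $\chi$ is a cutoff pulled back from the base and equal to $1$ near the chosen fibre. Over the product neighbourhood, this form is positive on the fibres. So it tames the complex structure for large $\lambda$. Near the chosen fibre it is a product form.

Form the symplectic sum using these product structures. The neck is the product of an annulus with $T$. On the annulus, interpolate between the complex structures coming from the two sides, and take the product with the complex structure of $T$. This gives an integrable complex structure on the sum, tamed by the sum form.

The result is a relatively minimal elliptic surface over $\mathbb{CP}^1$. In the first case it has twelve cuspidal fibres and no multiple fibres. In the second it has six cuspidal fibres and two double fibres. By the canonical bundle formula, it is a K3 surface or an Enriques surface respectively. A straight segment joins the sum form to a Kähler form. In the Enriques case, Lemma 5.1 upgrades deformation equivalence to symplectomorphism. ∎

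## 7. Proof of Theorem C

We first sort the possible sums. In a sum of blowup type, one summand is ruled and the result is birational to the other summand [U, §1].

In a sum along spheres, one of the two spheres has non-negative square. By McDuff [M1], after blowing down away from it, this sphere is a line or conic in $\mathbb{CP}^2$, or a fibre or section of an $S^2$-bundle. So that summand is rational or ruled. Up to blowups, the sum is one of the following:

* an ordinary blowdown;
* the rational blowdown of a $(-4)$-sphere;
* a sum of blowup type;
* a sum of two ruled manifolds along fibres, which is again ruled.

Now induct on the number of operations, and consider the last one. If it does not change the birational class, apart from discarding a rational or ruled summand, both statements follow from the inductive hypothesis. The same holds for a fibre sum of ruled manifolds.

If the last operation is a positive-genus sum not of blowup type, then $Z$ is a blowup of a smoothly nontrivial, relatively minimal sum. Usher's theorem gives $\kappa(Z)\ge0$, and together with Theorem B it gives (2).

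Finally, suppose that $Z$ is a rational blowdown of $X$. If $\kappa(Z)=-\infty$, then $\kappa(X)=-\infty$ by Theorem A(1), and the inductive hypothesis applies to $X$. If $\kappa(Z)=0$, then by Theorem A(2) either $Z_{\min}$ is a Kähler Enriques surface, or $Z$ is birational to $X$ and the inductive hypothesis applies again. ∎
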